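\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\cE}{\mathcal{E}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\disp}{\operatorname{disp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\girth}{\operatorname{girth}}

\title{Random labellings of expanders, and strong property (T)\\
for uniformly convex Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Gromov's random groups built from expanders almost surely have
Lafforgue's strong property (T) with respect to all uniformly convex Banach
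spaces, and that each of their affine isometric actions on such a space has
a fixed point. The same method produces a two-generated graphical $C'(1/6)$
group, and thus an acylindrically hyperbolic group, with these properties.
Consequently every countable group embeds in a two-generated group with strong
property (T), and a group with strong property (T) need not be a quotient of a
finitely presented one.
\end{abstract}

\section{Introduction}

This paper is about groups which have a fixed point whenever they act by affine
isometries on a uniformly convex Banach space.

Some hypothesis of this kind on the space is needed. Extending work of Brown
and Guentner \cite{BG}, Haagerup and Przybyszewska \cite{HP} gave every second
countable locally compact group a proper affine isometric action on a reflexive,
strictly convex space. They point out that their space is not uniformly convex.
Uniformly convex spaces are the ones of interest for the Novikov and
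Baum--Connes conjectures, and by a theorem of Yu \cite{Yu} every hyperbolic
group acts properly on one.

The main obstruction to such actions is Lafforgue's strong property (T)
\cite{Laf1,Laf2}. It requires that the projection onto the invariant vectors
be a norm limit of averaging operators, also for representations whose norms
grow at a small exponential rate. For Hilbert spaces and various classes of
Banach spaces, it has been established for higher rank groups and their lattices
\cite{Laf1,Laf2,Liao,dLdlS1,dlS3,Yao} and for lattices of
$\widetilde A_2$-buildings \cite{LSW}. The fixed point property on all uniformly
convex spaces for real higher rank groups is due to Oppenheim \cite{Opp1} and to
de Laat and de la Salle \cite{dLdlS3}. The latter authors note that higher rank
groups and their lattices were the only non-compact examples known to them; for
Steinberg groups see \cite{Opp2}. All these proofs use the geometry of higher
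rank. In the opposite direction, Lafforgue \cite{Laf1} showed that no infinite
hyperbolic group has strong property (T), even for Hilbert spaces.

Another source of rigid groups is Gromov's construction \cite{Gro}. One labels
the edges of a sequence of expanders by random words and takes the labels of the
cycles as relators. The resulting groups, often called Gromov monsters, have
property (T) \cite{Gro,Sil}. Naor and Silberman \cite{NS} proved that they have
fixed points on those uniformly convex spaces for which the expanders satisfy a
suitable vector valued Poincar\'e inequality, for instance on $L^p$,
$1<p<\infty$. Mendel and Naor \cite[Section 1.1]{MN} ask for expanders of
logarithmic girth which would allow this approach to reach all uniformly convex
spaces. Fixed point theorems for other models of random groups can be found in
\cite{dLdlS2,Opp3}.

Our main result (Theorem \ref{thm:monster}) is that Gromov monsters almost
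surely have a fixed point on \emph{every} uniformly convex Banach space, and in
fact have strong property (T) with respect to these spaces. Ordinary expanders
suffice, and the sequence may be as sparse as one likes. More precisely, there
are probability measures $p_n$ on the group, supported in balls of radius
$r_n\to\infty$, with the following property. For each uniformly convex space $X$
there are $\sigma,\gamma,C>0$ such that every representation $\pi$ on $X$ with
$\|\pi(g)\|\le Le^{\sigma|g|}$ satisfies
$$\|\pi(p_n)-Q\|\le CL^7e^{-\gamma r_n}\qquad\text{for large }n,$$
where $Q$ is a projection onto the invariant vectors.

The proof only needs a small proportion of the labels to be random. We can
therefore choose the others by Osajda's theorem \cite{Osa}, and obtain an
infinite graphical $C'(1/6)$ group with the same properties
(Theorem \ref{thm:sc}). This group is acylindrically hyperbolic, so strong
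property (T) is compatible with negative curvature in this sense. An
acylindrically hyperbolic group with fixed points on all $L^p$-spaces was
constructed earlier by Minasyan and Osin \cite{MO}. As corollaries, every
countable group embeds in a two-generated group with strong property (T) for
uniformly convex spaces, and Shalom's theorem \cite{Sha} that a discrete Kazhdan
group is a quotient of a finitely presented Kazhdan group has no analogue for
strong property (T).

We use no Poincar\'e inequality with values in $X$. Its place is taken by
Pisier's theorem \cite{Pis} that symmetric Markov semigroups with values in a
uniformly convex space are holomorphic in a sector. On an expander with $N$
vertices, the random labels make two averages along the heat flow agree up to an
error $N^{-c}$ until time $c\log N$. The flow reaches equilibrium at time
$C\log N$. Since the ratio of these two times is bounded, analytic continuation
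shows that the averages still agree at equilibrium, up to an error $N^{-c'}$.
This error is small enough to absorb the growth of the representation. The
argument does not cover the larger class of all spaces of nontrivial type, which
is the class considered in \cite{Laf2}.

\section{Affine actions and strong property (T)}

We begin with the classes of spaces and actions to be considered, and reduce
our results to a single inequality.

\begin{df}
For $0<\delta\le2$, let $\cE_\delta$ be the class of complex Banach spaces $X$
such that
\begin{equation}\label{eq:class}
\|u+v\|^2+\|u-v\|^2\le(4-\delta)\big(\|u\|^2+\|v\|^2\big),\qquad u,v\in X.
\end{equation}
\end{df}

\begin{rem}\label{rem:class}
The class $\cE_2$ consists of the Hilbert spaces. Every uniformly convex space
satisfies \eqref{eq:class} for some $\delta$. Indeed, otherwise there would be
sequences with $\|u_n\|\to1$, $\|v_n\|\to1$ and $\|u_n\pm v_n\|\to2$.

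Inequality \eqref{eq:class} bounds the norm of $(u,v)\mapsto(u+v,u-v)$ on
$X\oplus_2X$. Hence it passes from $X$ to the dual $X^*$ and to $L^2$-spaces
with values in $X$. If a real space satisfies \eqref{eq:class}, so does its
complexification with the norm
$$\|u+iv\|^2=\frac1\pi\int_0^{2\pi}\|u\cos t-v\sin t\|^2\,dt,$$
and operators extend to it with the same norm. Our results therefore apply to
real spaces as well.
\end{rem}

Let $\Gamma$ be a group with a finite symmetric generating set $S$ and word
length $|\cdot|$. We identify finitely supported measures on $\Gamma$ with
elements of the group algebra, and write $\check m$ for the image of $m$ under
$g\mapsto g^{-1}$.

\begin{df}
Let $\sigma\ge0$ and $L\ge1$. An affine action
$\alpha(g)\xi=\pi(g)\xi+b(g)$ of $\Gamma$ on a Banach space $X$ is a
\emph{$(\sigma,L)$-action} if $\|\pi(g)\|\le Le^{\sigma|g|}$ for all
$g\in\Gamma$. If $b=0$ we call it a \emph{$(\sigma,L)$-representation}. For
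$\xi\in X$ and a finitely supported probability measure $m$, put
$$\disp(\xi)=\max_{s\in S}\|\alpha(s)\xi-\xi\|,\qquad
\alpha(m)\xi=\sum_gm(g)\,\alpha(g)\xi.$$
\end{df}

Note that $\alpha(mm')=\alpha(m)\alpha(m')$. For any $s_1,\dots,s_k\in\Gamma$ we
have
\begin{equation}\label{eq:telescope}
\alpha(s_1\cdots s_k)\xi-\xi=\sum_{i=1}^k\pi(s_1\cdots s_{i-1})
\big(\alpha(s_i)\xi-\xi\big),
\end{equation}
so a $(\sigma,L)$-action satisfies
\begin{equation}\label{eq:growth}
\|\alpha(g)\xi-\xi\|\le L\,|g|\,e^{\sigma|g|}\disp(\xi),\qquad g\in\Gamma.
\end{equation}

\begin{df}\label{df:strongT}
We say that $\Gamma$ has \emph{strong property (T) for uniformly convex spaces}
if there are finitely supported symmetric probability measures $p_n$ with the
following property. For every $\delta$ there is $\sigma>0$ such that, for every
$L$, the operators $\pi(p_n)$ converge in norm to a projection onto the
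invariant vectors, uniformly over all $(\sigma,L)$-representations $\pi$ on
spaces in $\cE_\delta$.
\end{df}

This implies Lafforgue's strong Banach property (T) with respect to each class
$\cE_\delta$, where signed measures would be allowed; see \cite{Laf2,dlS1}. For
$\delta=2$ it implies strong property (T) as defined in \cite{Laf1}. Passing to
an equivalent norm only changes $L$, so all superreflexive spaces are covered.

\begin{df}\label{df:contracting}
A \emph{contracting sequence} for $\Gamma$ is a sequence of symmetric
probability measures $p_n$, supported in balls $\{|g|\le r_n\}$ with
$r_n\to\infty$, with the following property. For every $\delta$ there are
$\sigma,\gamma,C>0$ such that
\begin{equation}\label{eq:contract}
\disp\big(\alpha(p_n)\xi\big)\le CL^5e^{-\gamma r_n}\disp(\xi)
\end{equation}
for all $n$ and $L$, all $(\sigma,L)$-actions $\alpha$ on spaces
$X\in\cE_\delta$, and all $\xi\in X$.
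\end{df}

The image of a contracting sequence in a quotient of $\Gamma$ is again
contracting.

\begin{thm}\label{thm:criterion}
Assume that $\Gamma$ has a contracting sequence. Then $\Gamma$ has strong
property (T) for uniformly convex spaces. Moreover, for every $\delta$ there is
$\sigma>0$ such that, for every $L$, every $(\sigma,L)$-action on a space in
$\cE_\delta$ has a fixed point. In particular, every affine isometric action of
$\Gamma$ on a uniformly convex Banach space has a fixed point.
\end{thm}

\begin{proof}
We may decrease $\sigma$ in Definition \ref{df:contracting}, so assume
$\sigma\le\min\{1,\gamma/4\}$. Let $n$ be so large that
$\varepsilon=CL^5e^{-\gamma r_n}\le\frac12$, and put $\xi_k=\alpha(p_n)^k\xi$.
By \eqref{eq:contract} and \eqref{eq:growth},
$$\disp(\xi_k)\le\varepsilon^k\disp(\xi),\qquad
\|\xi_{k+1}-\xi_k\|\le Lr_ne^{\sigma r_n}\varepsilon^k\disp(\xi).$$
Thus $(\xi_k)$ converges to a fixed point.

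Now let $\alpha=\pi$ be linear. Then $\disp(\xi)\le4L\|\xi\|$. Hence
$\pi(p_n)^k$ converges in norm, as $k\to\infty$, to a projection $Q_n$ onto the
invariant vectors, and
\begin{equation}\label{eq:rate}
\|\pi(p_n)-Q_n\|\le8L^2r_ne^{\sigma r_n}\varepsilon\le C'L^7e^{-\gamma r_n/2}.
\end{equation}

It remains to see that $Q_n$ does not depend on $n$. The map
$g\mapsto\pi(g^{-1})^*$ is a $(\sigma,L)$-representation on
$X^*\in\cE_\delta$, and it sends the symmetric measure $p_n$ to $\pi(p_n)^*$. By
what we just proved, the range of $Q_n^*$ consists of invariant functionals.
This means that $Q_n\pi(g)=Q_n$ for all $g$. If $n'$ is another large index, it
follows that $Q_nQ_{n'}=Q_n$. On the other hand $Q_nQ_{n'}=Q_{n'}$, because the
two projections have the same range.
\end{proof}

\begin{rem}
The passage from a contraction of the displacement to a projection is the
mechanism of de la Salle's local characterization of Kazhdan projections
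\cite{dlS2}.
\end{rem}

\section{The heat flow with values in a uniformly convex space}

This section contains the two analytic facts that we need. Both are known. For
$0<\theta<\pi/2$, put
$$\Sigma_\theta=\{z\in\bC\setminus\{0\}:|\arg z|<\theta\}.$$
For a finite set $V$, the space $L^2(V;X)$ is formed with the uniform
probability measure.

The first lemma is due to Pisier \cite{Pis}, and rests on Kato's criterion for
holomorphy \cite{Kato}. We give the proof because the uniformity of the
constants is essential for us.

\begin{lem}\label{lem:sector}
For every $\delta$ there are $\theta$ and $K$ with the following property. Let
$A$ be a symmetric stochastic matrix on a finite set $V$, and put $\Delta=I-A$
and $P_z=e^{-z\Delta}$. Then for every $X\in\cE_\delta$,
$$\|P_z\|_{L^2(V;X)\to L^2(V;X)}\le K,\qquad z\in\Sigma_\theta.$$
\end{lem}

\begin{proof}
Since $L^2(V;X)\in\cE_\delta$, any two unit vectors $u,v$ of this space satisfy
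\begin{equation}\label{eq:nonsquare}
\|u+v\|+\|u-v\|\le2\sqrt{4-\delta}\le4-\delta/2.
\end{equation}
Let $t>0$. The matrix $P_{t/2}$ is symmetric and stochastic. By Birkhoff's
theorem there is a random permutation matrix $U$ with
$P_{t/2}=\bE U=\bE U^{-1}$. If $U'$ is an independent copy of $U$, then
$P_t=\bE\,U^{-1}U'$. For a unit vector $u$ we get
\begin{align*}
\|u-P_tu\|&\le\bE\|Uu-U'u\|,\\
2\|u-P_tu\|&\le2+2\|P_{t/2}u\|\le2+\bE\|Uu+U'u\|.
\end{align*}
Adding these and using \eqref{eq:nonsquare} gives $\|I-P_t\|\le2-\delta/6$.
Therefore $I+P_t$ is invertible, and its inverse has norm at most $6/\delta$.

For real $\tau\ne0$ we have
$$(\Delta-i\tau)\int_0^{\pi/|\tau|}e^{i\tau t}P_t\,dt=I+P_{\pi/|\tau|}.$$
Hence $\|(\Delta-i\tau)^{-1}\|\le K_1/|\tau|$, where $K_1=6\pi/\delta$. A
Neumann series gives $\|(\Delta-w)^{-1}\|\le2K_1/|\operatorname{Im}w|$ when
$w\neq0$ and $|\operatorname{Re}w|\le|\operatorname{Im}w|/(2K_1)$. Since the $P_t$ are
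contractions, also $\|(\Delta-w)^{-1}\|\le1/|\operatorname{Re}w|$ when
$\operatorname{Re}w<0$. So if $\tan2\theta=1/(2K_1)$, there is $K_2$, depending
only on $\delta$, such that
$$\|(\Delta-w)^{-1}\|\le K_2/|w|,\qquad w\neq0,\quad|\arg w|\ge\pi/2-2\theta.$$
For $z\in\Sigma_\theta$, write $P_z$ as the Cauchy integral of
$e^{-zw}(w-\Delta)^{-1}$ over the boundary of
$\Sigma_{\pi/2-2\theta}\cup\{|w|<1/|z|\}$. On the two rays,
$\operatorname{Re}(zw)\ge|zw|\sin\theta$. It follows that
$$\|P_z\|\le K_2\Big(e+\frac1\pi\int_1^\infty e^{-t\sin\theta}\,\frac{dt}t\Big).
\qedhere$$
\end{proof}

\begin{lem}\label{lem:twoconst}
Let $0<\theta<\pi/2$ and $0<a<1$. There is $\eta=\eta(\theta,a)>0$ with the
following property. Let $T>0$ and $0<\varepsilon\le1$. Let $\Phi$ be a
holomorphic function on $\Sigma_\theta$ with values in a Banach space, such that
$\|\Phi\|\le B$ on $\Sigma_\theta$ and $\|\Phi\|\le\varepsilon B$ on $(0,aT]$.
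Then $\|\Phi(T)\|\le\varepsilon^\eta B$.
\end{lem}

\begin{proof}
After rescaling and composing with a linear functional, we can assume that $T=1$
and that $\Phi$ is scalar. The statement is then the classical two-constants
theorem for the domain $\Sigma_\theta\setminus(0,a]$. The number $\eta$ is the
harmonic measure of the slit $(0,a]$ seen from the point $1$.
\end{proof}

\begin{rem}
Holomorphy has been combined with harmonic measure before, in order to estimate
vector valued heat semigroups; see in particular the construction of base graphs
in \cite{MN}.
\end{rem}

\section{Labelled expanders}

We now describe the graphs and labellings that will be used. Graphs are finite
and simple. A graph with vertex set $V$ has \emph{expansion} $h$ if
$|\partial Y|\ge h|Y|$ for all $Y\subset V$ with $|Y|\le|V|/2$, where
$\partial Y$ is the set of edges leaving $Y$.

\begin{df}
Let $D\ge2$ and $0<h\le1$. A \emph{$(D,h)$-pair} $(\Theta,M)$ consists of a
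graph $\Theta$ with $N$ vertices and degrees at most $D$, and a matching $M$ in
$\Theta$ with at least $hN$ edges, such that the graph $\Theta-M$ obtained by
deleting these edges has expansion $h$.
\end{df}

\begin{lem}\label{lem:matching}
For all $D\ge2$ and $h_0>0$ there are $h>0$ and $g_0$ with the following
property. If $\Theta$ has degrees between $2$ and $D$, expansion $h_0$ and girth
at least $g_0$, then $(\Theta,M)$ is a $(D,h)$-pair for some matching $M$.
\end{lem}

\begin{proof}
Put $k=\lceil2/h_0\rceil$ and $g_0=k+2$. Let $M$ be a maximal set of edges at
mutual distances greater than $2k$. Every vertex is within distance $2k+1$ of an
endpoint of an edge of $M$, so $N\le2|M|D^{2k+2}$.

Let $|Y|\le N/2$. For each $e\in M\cap\partial Y$, choose a non-backtracking
path of length $k$ which starts at the endpoint of $e$ in $Y$ and does not begin
with $e$. By the girth assumption and the choice of $M$, these paths are simple,
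pairwise disjoint, and contain no edge of $M$. Each of them either contains an
edge of $\partial Y\setminus M$ or lies in $Y$. Hence
$|M\cap\partial Y|\le|\partial Y\setminus M|+|Y|/k$, and
$$h_0|Y|\le|\partial Y|\le2|\partial Y\setminus M|+h_0|Y|/2.$$
So $\Theta-M$ has expansion $h_0/4$.
\end{proof}

For the rest of this section and in the next one, we fix a free group $F$ of
finite rank, with its word length, and an integer $j\ge1$. We also fix a
symmetric probability measure $\nu$ on $\{g\in F:|g|\le j\}$ whose support
generates a subgroup of finite index in $F$. Let $\beta\ge3$ be the number of
elements of length at most $j$.

\begin{df}
A \emph{labelling} of a graph assigns to each oriented edge $(x,y)$ an element
$\ell(x,y)\in F$ of length at most $j$, in such a way that
$\ell(y,x)=\ell(x,y)^{-1}$. The label of a path is the product of the labels of
its edges. The group \emph{defined} by a family of labelled graphs is the
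quotient of $F$ by the normal closure of the labels of all closed paths.
\end{df}

Let $(\Theta,M)$ be a labelled $(D,h)$-pair with vertex set $V$ and $|V|=N$. Let
$A$ be the symmetric stochastic matrix with $A(x,y)=1/D$ for the edges of
$\Theta-M$, and with all other off-diagonal entries equal to zero. By Cheeger's
inequality, the eigenvalues of $\Delta=I-A$ on the orthogonal complement of the
constants are at least $\lambda=h^2/(2D^2)$. Therefore
\begin{equation}\label{eq:mixing}
|P_t(x,y)-1/N|\le e^{-\lambda t},\qquad x,y\in V,\ t\geq 0.
\end{equation}

Let $W$ be the set of endpoints of the edges of $M$, and let $x^*$ denote the
partner of $x\in W$. For $x\in W$ and $s\in\supp\nu$, put
$$\rho(x)=\frac1{|W|},\qquad
\rho_s(x)=\begin{cases}\dfrac1{\nu(s)|W|}&\text{if }\ell(x,x^*)=s,\\[2ex]
0&\text{otherwise.}\end{cases}$$
Since $\nu$ is symmetric,
\begin{equation}\label{eq:flip}
\rho_{s^{-1}}(x^*)=\rho_s(x).
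\end{equation}
Let $\tau_{k,x}$ be the probability measure on $F$ which is the law of the label
of $k$ steps of the Markov chain $A$ started at $x$. A step which stays at a
vertex has trivial label. Define signed measures on $F$ by
$$\kappa_{s,k}=\sum_{x\in W}\big(\rho_s(x)-\rho(x)\big)\,\tau_{k,x}.$$

\begin{df}
The labelling is \emph{balanced} if $N\ge2^8$ and
$$\|\kappa_{s,k}\|_1\le N^{-1/8}\qquad\text{for all }s\in\supp\nu
\text{ and all }0\le k\le k_0:=\frac{\log N}{2\log\beta}.$$
\end{df}

\begin{lem}\label{lem:balanced}
Let $(\Theta,M)$ be a $(D,h)$-pair with $N\ge2^8$. Label the edges outside $M$
arbitrarily, and label the edges of $M$ independently with law $\nu$. Then the
labelling is balanced with probability at least $1-CN^{-1/4}\log N$, where $C$
depends only on $\nu$ and $h$.
\end{lem}

\begin{proof}
The measures $\tau_{k,x}$ do not depend on the labels of $M$. The random
variables $Z_x=\rho_s(x)-\rho(x)$ have mean zero and variance at most
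$1/(\nu(s)|W|^2)$, and the pairs $(Z_x,Z_{x^*})$ belonging to different edges of
$M$ are independent. Hence
$$\bE\|\kappa_{s,k}\|_2^2\le\frac2{\nu(s)|W|^2}\sum_{x\in W}\|\tau_{k,x}\|_2^2
\le\frac2{\nu(s)|W|}\le\frac1{\nu(s)hN}.$$
For $k\le k_0$, the measure $\kappa_{s,k}$ is supported in the ball of radius
$jk$, which has at most $\beta^k\le N^{1/2}$ elements. By the Cauchy--Schwarz
inequality, $\bE\|\kappa_{s,k}\|_1^2\le N^{-1/2}/(\nu(s)h)$. Thus
$\|\kappa_{s,k}\|_1>N^{-1/8}$ has probability at most $N^{-1/4}/(\nu(s)h)$. Now
sum over $s$ and $k$.
\end{proof}

\begin{rem}
The idea of exploiting the equidistribution of the labels of paths of length
$c\log N$ goes back to Gromov \cite{Gro}; see also \cite{Sil,NS}.
\end{rem}

\section{Construction of a contracting sequence}

The following theorem is the central step. It concerns a single graph and is
deterministic.

\begin{thm}\label{thm:single}
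Let $(\Theta,M)$ be a $(D,h)$-pair with $N$ vertices and a balanced labelling,
and let $\Gamma$ be a quotient of the group it defines. There is a symmetric
probability measure $p$ on $\Gamma$, supported in the ball of radius
$r=6C_0\log N$, with the following property. For every $\delta$ there are
$\sigma,\gamma,C>0$ such that
$$\disp\big(\alpha(p)\xi\big)\le CL^5e^{-\gamma r}\disp(\xi)$$
for all $L$, all $(\sigma,L)$-actions $\alpha$ of $\Gamma$ on spaces
$X\in\cE_\delta$, and all $\xi\in X$. The constant $C_0>0$ depends only on
$F,j,\nu,D,h$, and $\sigma,\gamma,C$ depend only on these data and on $\delta$.
\end{thm}

\begin{proof}
We give $\Gamma$ the generating set $S$ coming from the free generators of $F$
and their inverses, and denote elements of $F$ and their images in $\Gamma$ by
the same letters.

Closed paths have trivial label in $\Gamma$. So there is a map $f:V\to\Gamma$,
sending some vertex to the identity, such that $f(y)=f(x)\ell(x,y)$ for every
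oriented edge $(x,y)$. Let $g_1,\dots,g_q$ represent the left cosets of the
subgroup $\langle\supp\nu\rangle$ of $F$. Expansion implies that the diameter of
$\Theta$ is at most a constant times $\log N$. We can therefore choose $C_0\ge1$
such that $R=C_0\log N$ satisfies $|f(x)|\le R$ and $|g_i|\le R$ for all $x$ and
$i$. Define probability measures on $\Gamma$ by
$$m=\sum_{x\in W}\sum_{y\in V}\frac{\rho(x)}N\,f(x)^{-1}f(y),\qquad
\mu=\frac1q\sum_{i=1}^qg_i\,m,\qquad p=\mu\check\mu.$$
They are supported in the balls of radius $2R$, $3R$ and $6R$ respectively, and
$p$ is symmetric.

Let $\alpha$ be a $(\sigma,L)$-action on $X\in\cE_\delta$ with linear part $\pi$,
where for the moment $\sigma\in(0,1]$ is arbitrary. Let $\xi\in X$. Below, $C$
and $c$ denote positive constants which may change from line to line and depend
only on $F,j,\nu,D,h,\delta$. Put
$$B=L^2Re^{2\sigma R}\disp(\xi),\qquad u(y)=\alpha(f(y))\xi\quad(y\in V).$$
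By \eqref{eq:growth},
\begin{align}
\|\pi(f(x)^{-1})\|\,\|u(y)-\xi\|&\le B&&\text{for }x,y\in V,\label{eq:B1}\\
\|\alpha(g)\xi-\xi\|&\le2B&&\text{for }|g|\le2R.\label{eq:B2}
\end{align}
For $s\in\supp\nu$, consider the entire $X$-valued function
\begin{equation}\label{eq:Phi}
\Phi_s(z)=\sum_{x\in W}\big(\rho_s(x)-\rho(x)\big)\,
\pi(f(x)^{-1})\big[(P_zu)(x)-u(x)\big],
\end{equation}
where $P_z=e^{-z(I-A)}$. The rows of $P_z$ have sum $1$, and
$$\pi(f(x)^{-1})\big[u(y)-u(x)\big]=\alpha\big(f(x)^{-1}f(y)\big)\xi-\xi.$$
So we also have
\begin{equation}\label{eq:Phi2}
\Phi_s(z)=\sum_{x\in W}\sum_{y\in V}\big(\rho_s(x)-\rho(x)\big)P_z(x,y)
\big[\alpha\big(f(x)^{-1}f(y)\big)\xi-\xi\big].
\end{equation}

\medskip\noindent\emph{Step 1: complex times.}
Let $\theta$ and $K$ be given by Lemma \ref{lem:sector}. We have
$P_zu-u=(P_z-I)(u-\xi)$, and $|\rho_s(x)-\rho(x)|\le C/N$ because $|W|\ge2hN$.
By \eqref{eq:Phi} and \eqref{eq:B1}, for $z\in\Sigma_\theta$,
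\begin{equation}\label{eq:step1}
\|\Phi_s(z)\|\le C\max_{x}\|\pi(f(x)^{-1})\|\,(K+1)\,\|u-\xi\|_{L^2(V;X)}\le CB.
\end{equation}

\medskip\noindent\emph{Step 2: short times.}
The image of $\kappa_{s,k}$ in $\Gamma$ is
$$\sum_{x\in W}\sum_{y\in V}\big(\rho_s(x)-\rho(x)\big)A^k(x,y)\,f(x)^{-1}f(y),$$
and it is supported in the ball of radius $2R$. Expand
$P_t=e^{-t}\sum_kt^kA^k/k!$ in \eqref{eq:Phi2}. By \eqref{eq:B2},
$$\|\Phi_s(t)\|\le2B\sum_{k\ge0}\frac{e^{-t}t^k}{k!}\,\|\kappa_{s,k}\|_1,
\qquad t>0.$$
Here $\|\kappa_{s,k}\|_1\le N^{-1/8}$ for $k\le k_0$, and
$\|\kappa_{s,k}\|_1\le C$ for all $k$. If $t\le k_0/4$, then
$$\sum_{k>k_0}\frac{e^{-t}t^k}{k!}\le e^{(e-1)t-k_0}\le e^{-k_0/2}
=N^{-1/(4\log\beta)}.$$
Hence
\begin{equation}\label{eq:step2}
\|\Phi_s(t)\|\le CN^{-c}B,\qquad0<t\le k_0/4.
\end{equation}

\medskip\noindent\emph{Step 3: equilibrium.}
Put $T=2\lambda^{-1}\log N$. Then $k_0/4=aT$, where
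$a=\lambda/(16\log\beta)\in(0,1)$ does not depend on $N$. Lemma
\ref{lem:twoconst}, together with \eqref{eq:step1} and \eqref{eq:step2}, gives
$$\|\Phi_s(T)\|\le CN^{-c}B.$$
By \eqref{eq:mixing}, $|P_T(x,y)-1/N|\le N^{-2}$. So replacing $P_T(x,y)$ by
$1/N$ in \eqref{eq:Phi2} changes the sum by at most $CB/N$ in norm. With the
notation
$$\zeta_x=\frac1N\sum_{y\in V}\alpha\big(f(x)^{-1}f(y)\big)\xi,$$
we obtain
\begin{equation}\label{eq:step3}
\Big\|\sum_{x\in W}\big(\rho_s(x)-\rho(x)\big)(\zeta_x-\xi)\Big\|\le CN^{-c}B.
\end{equation}

\medskip\noindent\emph{Step 4: almost invariance.}
Put
$$\xi'=\alpha(m)\xi=\sum_{x\in W}\rho(x)\zeta_x,\qquad
\omega_s=\sum_{x\in W}\rho_s(x),\qquad
v_s=\sum_{x\in W}\rho_s(x)(\zeta_x-\xi').$$
The case $k=0$ of the balance condition says that
$|\omega_s-1|\le N^{-1/8}\le\frac12$. The vector in \eqref{eq:step3} equals
$v_s+(\omega_s-1)(\xi'-\xi)$, and $\|\xi'-\xi\|\le2B$. Thus
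$\|v_s\|\le CN^{-c}B$ for every $s\in\supp\nu$.

If $\rho_s(x)\ne0$, then $f(x^*)=f(x)s$, and therefore
$\zeta_x=\alpha(s)\zeta_{x^*}$. Using \eqref{eq:flip} we find
$$v_s-\pi(s)v_{s^{-1}}=\sum_{x\in W}\rho_s(x)
\big[(\zeta_x-\xi')-(\alpha(s)\zeta_{x^*}-\alpha(s)\xi')\big]
=\omega_s\big(\alpha(s)\xi'-\xi'\big).$$
Since $\|\pi(s)\|\le CL$, this proves
\begin{equation}\label{eq:step4}
\|\alpha(s)\xi'-\xi'\|\le CLN^{-c}B,\qquad s\in\supp\nu.
\end{equation}

\medskip\noindent\emph{Step 5: conclusion.}
Let $g\in S$. We have $gg_i=g_{i'}w_i$, where $i\mapsto i'$ is a permutation and
$w_i$ is a product of at most $C$ elements of $\supp\nu$. Hence
$$\alpha(g)\alpha(\mu)\xi-\alpha(\mu)\xi=\frac1q\sum_{i=1}^q
\pi(g_{i'})\big(\alpha(w_i)\xi'-\xi'\big).$$
Expand each term by \eqref{eq:telescope}. Only the operators of group elements
of length at most $C$ occur, so \eqref{eq:step4} gives
$$\disp\big(\alpha(\mu)\xi\big)\le CL^2N^{-c}B=CL^4Re^{2\sigma R}N^{-c}\disp(\xi).$$
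This holds for every $\xi\in X$. We apply it to $\alpha(\check\mu)\xi$, which by
\eqref{eq:growth} has displacement at most $CLRe^{3\sigma R}\disp(\xi)$. The
result is
$$\disp\big(\alpha(p)\xi\big)\le CL^5R^2e^{5\sigma R}e^{-cR/C_0}\disp(\xi).$$
The constants $C$ and $c$ do not depend on $\sigma$. So the theorem holds with
$\sigma=\min\{1,c/(10C_0)\}$ and $\gamma=c/(24C_0)$.
\end{proof}

\begin{cor}\label{cor:pairs}
Let $(\Theta_n,M_n)$ be $(D,h)$-pairs whose numbers of vertices tend to
infinity. Label the edges outside the $M_n$ arbitrarily, and label the edges of
the $M_n$ independently with law $\nu$. Then almost surely the group defined by
$(\Theta_n)$ has a contracting sequence.
\end{cor}

\begin{proof}
By Lemma \ref{lem:balanced}, the probability that $\Theta_n$ is balanced tends
to $1$. Hence almost surely infinitely many $\Theta_n$ are balanced. Apply
Theorem \ref{thm:single} to each of them.
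\end{proof}

We can now state the main theorem of the paper.

\begin{thm}\label{thm:monster}
Let $(\Theta_n)$ be a sequence of graphs with degrees between $2$ and $D$, with
a common expansion $h_0>0$, and with girth tending to infinity. Label all edges
independently with law $\nu$, and let $\Gamma$ be the group defined by these
labelled graphs. Then almost surely $\Gamma$ has a contracting sequence. In
particular, almost surely:
\begin{enumerate}
\item $\Gamma$ has strong property (T) for uniformly convex spaces.
\item Every affine isometric action of $\Gamma$ on a uniformly convex Banach
space has a fixed point. The same holds for affine actions whose linear part is
uniformly bounded, or has sufficiently small exponential growth in terms of the
space.
\end{enumerate}
\end{thm}

\begin{proof}
For large $n$, choose matchings $M_n$ by Lemma \ref{lem:matching}. Condition on
the labels outside the $M_n$, and apply Corollary \ref{cor:pairs} and
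Theorem \ref{thm:criterion}.
\end{proof}

\begin{ex}
Let $\nu$ be the law of a product of $j$ independent, uniformly chosen elements
among the free generators of $F$ and their inverses. Its support generates $F$
if $j$ is odd, and a subgroup of index $2$ if $j$ is even. This is Gromov's
model. For suitable sparse sequences of expanders of logarithmic girth and for
large $j$, the group $\Gamma$ is infinite with positive probability
\cite{Gro,AD}. Theorem \ref{thm:monster} applies to these groups and to all
their quotients.
\end{ex}

\begin{rem}
In the special case of isometric actions on $L^p$-spaces, $1<p<\infty$, the
fixed point statement for Gromov's groups is due to Naor and Silberman
\cite{NS}.
\end{rem}

\section{Small cancellation groups with strong property (T)}

In this last section we use the freedom in Corollary \ref{cor:pairs} to
construct an example satisfying a small cancellation condition.

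\begin{df}
Consider a family of connected graphs whose oriented edges are labelled by
letters of a finite alphabet and their inverses. The labelling is
\emph{reduced} if the edges leaving each vertex have distinct labels. A
\emph{piece} is a non-backtracking path whose label is also read along a
different non-backtracking path in the family. The family satisfies
$C'(\epsilon)$ if it is reduced and, for each graph $\Theta$ of the family, every
piece in $\Theta$ has length less than $\epsilon\girth\Theta$.
\end{df}

We shall use the following results.
\begin{itemize}
\item[(a)] (Osajda \cite{Osa}.) Let $\epsilon>0$. Every sequence of connected
graphs with bounded degrees, girth tending to infinity, and bounded ratio of
diameter to girth has a subsequence which admits a $C'(\epsilon)$ labelling over
a finite alphabet.
\item[(b)] (Gromov, Ollivier, Gruber \cite{Gro,Oll,Gru}.) The group defined by a
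$C'(1/6)$ family is torsion-free of cohomological dimension at most $2$, and
each graph of the family embeds in its Cayley graph. If the family is finite,
the group is hyperbolic.
\item[(c)] (Gruber and Sisto \cite{GS}.) The group defined by a $C'(1/6)$ family
of finite graphs is virtually cyclic or acylindrically hyperbolic.
\end{itemize}

\begin{thm}\label{thm:sc}
For every $0<\epsilon\le1/6$ there is a $C'(\epsilon)$ family of finite graphs
defining an infinite two-generated group $\Gamma$ which has a contracting
sequence. Thus $\Gamma$ is torsion-free, has cohomological dimension $2$, is
acylindrically hyperbolic, and satisfies both conclusions of
Theorem \ref{thm:monster}.
\end{thm}

\begin{proof}
Take a sequence $(\Theta_n)$ of expanders of fixed degree whose girths
$\girth\Theta_n\to\infty$ are at least a constant times the logarithm of the
number of vertices, for example from \cite{LPS}. After discarding finitely many
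of them, we can assume that $\epsilon\girth\Theta_n>3$ and that
Lemma \ref{lem:matching} provides $(D,h)$-pairs $(\Theta_n,M_n)$.

Let $\overline\Theta_n$ be obtained from $\Theta_n$ by contracting the edges of
$M_n$. It has degrees at most $2D-2$, its diameter is at most that of
$\Theta_n$, and
$$\tfrac12\girth\Theta_n\le\girth\overline\Theta_n\le\girth\Theta_n.$$
By (a), after passing to a subsequence, the graphs $\overline\Theta_n$ have a
$C'(\epsilon/3)$ labelling over an alphabet $\{t_1,\dots,t_d\}$. This labels the
edges of $\Theta_n$ outside $M_n$. Label the edges of $M_n$ by
$a^{\pm1},b^{\pm1}$, where $a$ and $b$ are two new letters. Finally, for a large
integer $q$ and $i=1,\dots,d$, put
$$w_i=ab^{iq+1}ab^{iq+2}\cdots ab^{iq+q},$$
and add to the family a cycle $O_i$ with label $t_i^{-1}w_i$.

We claim that this family satisfies $C'(\epsilon)$, whatever labels are chosen
on the $M_n$. It is reduced, because each $\overline\Theta_n$ is reduced and each
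vertex of $\Theta_n$ meets at most one edge of $M_n$. There are three kinds of
pieces.

Suppose a path of length $k\ge2$ in $\Theta_n$ has the same label as a different
path in some $\Theta_{n'}$. Contracting the matchings gives non-backtracking
paths in $\overline\Theta_n$ and $\overline\Theta_{n'}$ with the same label and
of length at least $(k-1)/2$. These paths are different. Otherwise the original
paths would share an oriented edge in the same position, and would coincide
since the labelling is reduced. Hence $(k-1)/2<\frac\epsilon3\girth\Theta_n$,
which gives $k<\epsilon\girth\Theta_n$. Pieces of length $1$ satisfy this bound
as well.

A non-backtracking path in $\Theta_n$ never has two consecutive letters from
$\{a^{\pm1},b^{\pm1}\}$, whereas every path of length $4$ in $O_i$ has. So a
piece shared by $\Theta_n$ and $O_i$ has length at most $3$.

A word read along two different paths in the cycles $O_1,\dots,O_d$ contains no
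letter $t_i^{\pm1}$ and no subword $(ab^ka)^{\pm1}$. Its length is therefore at
most $2(d+1)q+1$. Each $O_i$ has length at least $q^2$, so the claim holds when
$q$ is large.

Let $\Gamma$ be the group defined by the whole family. Eliminating the
generators $t_i=w_i$, we see that $\Gamma$ is the quotient of $F=F(a,b)$ defined
by the graphs $\Theta_n$, in which the edges outside $M_n$ now carry labels
$w_i^{\pm1}$. Put $j=\max_i|w_i|$, and let $\nu$ be the uniform measure on
$\{a^{\pm1},b^{\pm1}\}$. By Corollary \ref{cor:pairs}, the labels of the $M_n$ can
be chosen so that $\Gamma$ has a contracting sequence.

By (b), $\Gamma$ is infinite and torsion-free, of cohomological dimension at
most $2$. By Theorem \ref{thm:criterion} it satisfies both conclusions of
Theorem \ref{thm:monster}. In particular it has property (T), so it is neither
free nor virtually cyclic. Hence its cohomological dimension is $2$, and it is
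acylindrically hyperbolic by (c).
\end{proof}

\begin{rem}
The words $w_i$ are those of Rips \cite{Rips}. Lafforgue \cite{Laf1} proved that
a group with strong property (T) has bounded orbits on every hyperbolic graph of
bounded degree. Theorem \ref{thm:sc} shows that the bound on the degree cannot
be omitted, even for acylindrical actions.
\end{rem}

\begin{cor}
\begin{enumerate}
\item Every countable group embeds in a two-generated group which satisfies both
conclusions of Theorem \ref{thm:monster}.
\item Every countable acylindrically hyperbolic group has a finitely generated
acylindrically hyperbolic quotient which satisfies both conclusions of
Theorem \ref{thm:monster}.
\end{enumerate}
\end{cor}

\begin{proof}
Every quotient of the group $\Gamma$ of Theorem \ref{thm:sc} has a contracting
sequence. Acylindrically hyperbolic groups are SQ-universal \cite{DGO,Osin},
that is, every countable group embeds in one of their quotients. This proves the
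first statement. Any two countable acylindrically hyperbolic groups have a
common finitely generated acylindrically hyperbolic quotient \cite{MO}, which
proves the second.
\end{proof}

\begin{cor}
Let $\Gamma$ be the group of Theorem \ref{thm:sc}, and let $G$ be any finitely
presented group which surjects onto $\Gamma$. Then $G$ does not have strong
property (T), even for Hilbert spaces, and $G$ has an affine isometric action
without a fixed point on an $\ell^p$-space, for some $2\le p<\infty$.
Consequently neither strong property (T) nor the fixed point property on all
uniformly convex spaces is open in the space of marked groups.
\end{cor}

\begin{proof}
Let $\Gamma_k$ be the group defined by $O_1,\dots,O_d$ and
$\Theta_1,\dots,\Theta_k$. It is hyperbolic by (b), and it is infinite because it
surjects onto $\Gamma$. The group $\Gamma$ is the direct limit of the
$\Gamma_k$. Since $G$ is finitely presented, the map $G\to\Gamma$ factors through
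$\Gamma_k$ for large $k$. For still larger $k$, the image of $G$ in $\Gamma_k$
contains $a$ and $b$, so $\Gamma_k$ is a quotient of $G$.

Now $\Gamma_k$ fails strong property (T) by \cite{Laf1}, and it acts properly on
an $\ell^p$-space by \cite{Yu}. This gives the two assertions about $G$. The last
assertion follows because $\Gamma_k$ converges to $\Gamma$ as a marked group.
\end{proof}

\end{document}
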